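# Exponential Parallel Repetition for All Multiplayer Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the multiplayer parallel repetition conjecture. For every finite one-round game $G$ with classical value less than $1$, with any number of players and any question distribution, the value of the $n$-fold repetition is at most $e^{-cn}$ for some $c>0$. More generally, the probability of winning a $\mathrm{val}(G)+\varepsilon$ fraction of the copies is exponentially small. For a fixed number of questions, the rate is polynomial in $\varepsilon$ and in the inverse of the answer length. We also show that, for four or more players, the rate must depend on the number of questions. The proof is elementary: it eliminates the variables of the game one at a time, replacing each by a best response to a number of samples that does not depend on $n$.

## 1. Introduction

A $k$-player game $G$ consists of a finitely supported distribution $\mu$ on question tuples $q=(q^1,\dots,q^k)$, finite answer sets $A_1,\dots,A_k$, and a payoff $u(q,a^1,\dots,a^k)\in[0,1]$. Player $j$ sees only $q^j$ and answers $a^j\in A_j$. The value $\mathrm{val}(G)$ is the largest possible expected payoff.

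In the repeated game $G^n$, the verifier draws $n$ independent tuples. Each player sees all $n$ of her own questions and returns $n$ answers. For payoffs in $\{0,1\}$, $\mathrm{val}(G^n)$ is the largest probability of winning all $n$ copies. All strategies in this paper are classical, so we may take them to be deterministic. We write

$$m=|\mathrm{supp}\,\mu|,\qquad \ell=2+\sum_{j=1}^k\log_2|A_j| .$$

The parallel repetition conjecture goes back to Fortnow, Rompel and Sipser [FRS]. It asserts that $\mathrm{val}(G)<1$ implies $\mathrm{val}(G^n)\le e^{-\Omega_G(n)}$.

### 1.1 Previous results

Raz [Raz] proved the conjecture for two players. Holenstein [Hol] obtained the rate $\Omega(\varepsilon^3/\ell)$ for games of value $1-\varepsilon$, and Rao [Rao] proved a concentration version.

For three or more players the conjecture has remained open; see [BM] for an account as of October 2026. The only general result is Verbitsky's theorem [Ver] that $\mathrm{val}(G^n)\to0$. It uses the density Hales–Jewett theorem and gives a bound of inverse-Ackermann type. Better bounds were known for special classes:

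| Class of games | Bound on $\mathrm{val}(G^n)$ | Source |
|---|---|---|
| Anchored, connected, or projection games | $e^{-\Omega(n)}$ | [BVY], [DHVY], [BBKLM1] |
| The GHZ game, many 3-XOR games, and finally all XOR games | $e^{-\Omega(n)}$ | [BKM], [BBKLM2], [BM] |
| Three players, GHZ question support | $e^{-n^{\Omega(1)}}$ | [LLM] |
| Three players, binary questions | $n^{-\Omega(1)}$ | [GHMRZ], [GMRZ] |
| No $(k-1)$-player marginal has a nontrivial Abelian embedding | $1/\log\cdots\log n$ | [BBKLMM] |

### 1.2 New results

**Theorem 1 (parallel repetition and concentration).** There is a function $C(m)=2^{m^2+O(m)}$ with the following property. Let $G$ be any game, let $0<\varepsilon\le1$, and put

$$c=(\varepsilon/\ell)^{C(m)}.$$

For every $n\ge1$ and every strategy for $G^n$,

$$\Pr\big[\text{the average payoff over the $n$ copies is at least }\mathrm{val}(G)+\varepsilon\big]\le e^{-cn}.$$

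In particular, if the payoffs lie in $\{0,1\}$ and $\mathrm{val}(G)\le1-\varepsilon$, then $\mathrm{val}(G^n)\le e^{-cn}$.

Moshkovitz [Mos] and Bhangale, Saptharishi, Varma and Venkat [BSVV] sought an elementary route to parallel repetition through *fortification*. They modify a two-player game so that conditioning on a large rectangle cannot raise its value by much. We show that the average payoff of a repeated game is always robust in a similar sense. This holds for any number of players, needs no modification of the game, and allows conditioning on any event of probability at least $e^{-cn}$.

**Theorem 2 (robustness).** Let $G,\varepsilon,c$ be as in Theorem 1. Let $\nu$ be any distribution on $n$-tuples of question tuples with $\mathrm{KL}(\nu\|\mu^n)\le cn$. When the questions are drawn from $\nu$, every strategy has expected average payoff less than $\mathrm{val}(G)+\varepsilon$.

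*Proof of Theorem 1 from Theorem 2.* Let $E$ be the event in Theorem 1, and suppose that $\mu^n(E)>e^{-cn}$. Then $\nu=\mu^n(\cdot\mid E)$ satisfies $\mathrm{KL}(\nu\|\mu^n)=\ln(1/\mu^n(E))<cn$. Under $\nu$ the average payoff is always at least $\mathrm{val}(G)+\varepsilon$, contradicting Theorem 2. ∎

The bound survives a linear amount of communication. If the players may first broadcast $b$ bits interactively, the probability in Theorem 1 is at most $2^be^{-cn}$. Indeed, answering as if a fixed transcript had occurred is a strategy without communication, and we can take a union bound over transcripts. This covers, for example, number-on-the-forehead inputs.

A polynomial loss in $\ell$ is necessary. Hązła, Holenstein and Rao [HHR] give three-player games with $m=3$, $\ell=\Theta(n)$, $\mathrm{val}(G)\le2/3$ and $\mathrm{val}(G^n)=\Omega(1/n)$. They leave open whether a bound like Raz's, depending only on $\varepsilon$ and $\ell$, holds for more than two players. We show that it fails for four.

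**Theorem 3 (the rate must depend on the questions).** There are absolute constants $\varepsilon_0>0$ and $\ell_0$ such that, for every $n$, some four-player game $G$ has $\ell\le\ell_0$, $\mathrm{val}(G)\le1-\varepsilon_0$ and $\mathrm{val}(G^n)\ge1/2$.

### 1.3 The idea

View $G$ as a constraint satisfaction problem. There is one constraint for each question tuple, and one variable for each pair (player, question). The *scope* of a variable is the set of constraints in which it occurs.

A strategy for $G^n$ supplies a value for each variable, as a function of a coordinate $i$ and the question string $x$. This function is *blind* on the variable's scope: it cannot distinguish between symbols of $x$ that lie in the scope. If $\nu$ has small divergence from a product distribution, the function says almost nothing about which element of its scope equals $x_i$. So if every scope were the set of all constraints, these values would give a solution to a single copy of the game.

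We reach that situation by eliminating variables. To eliminate a variable with scope $B$, we draw fresh question strings from $\nu$ that look the same to it. We restrict attention to coordinates at which a given fresh string has a prescribed symbol $q\in B$ whenever the original string has any symbol of $B$. On the fresh strings we record the other variables of constraint $q$. We do this for every $q\in B$ and replace the eliminated variable by a best response to the records.

Two facts drive the argument.

1. The record of a variable with scope $C\ni q$ is blind on the larger set $B\cup C$. Thus scopes grow, and the process ends.
2. The number of samples needed depends on the size of the eliminated variable's alphabet, but not on $n$. Thus each elimination multiplies the divergence by a constant.

Several ingredients have precedents. Blind functions correspond to the insensitive sets in proofs of the density Hales–Jewett theorem [Pol]. Extending a probability space to gain more such functions is inspired by Austin's sated extensions [Aus]. Conditionally independent copies are used for parallel repetition in [HHR] and [BM]. Revealing random coordinates to stabilize a conditional distribution follows [FK] and the pinning lemma of [Mon, RT]. The sampling step is the standard learning bound for a finite hypothesis class.

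## 2. Preliminaries

Entropy $H$, mutual information $\mathrm{MI}$ and divergence $\mathrm{KL}$ use natural logarithms. Total variation distance is $\mathrm{TV}(P,P')=\frac12\|P-P'\|_1$. The expectations of a $[0,1]$-valued function under $P$ and $P'$ differ by at most $\mathrm{TV}(P,P')$. A *$\theta$-random* subset contains each element independently with probability $\theta$.

We use the following standard facts, along with convexity and data processing for $\mathrm{KL}$.

* **(F1)** The chain rule for $\mathrm{KL}$. In particular, for any function $\phi$,
$$\mathbb E_{\nu}\,\mathrm{KL}\big(\nu(\cdot\mid\phi)\,\|\,\lambda(\cdot\mid\phi)\big)\le \mathrm{KL}(\nu\|\lambda).$$
* **(F2)** If $\lambda=\lambda_1\times\dots\times\lambda_n$ and $\nu$ has marginals $\nu_i$, then $\sum_i\mathrm{KL}(\nu_i\|\lambda_i)\le\mathrm{KL}(\nu\|\lambda)$.
* **(F3)** Pinsker's inequality: $\mathrm{TV}(\nu,\lambda)\le\sqrt{\mathrm{KL}(\nu\|\lambda)/2}$.
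* **(F4)** If $\lambda(E)=p$ and $\nu(E)\le p/2$, then $\mathrm{KL}(\nu\|\lambda)\ge p/8$.
* **(F5)** Hoeffding's maximal inequality: if $Z_1,\dots,Z_t$ are i.i.d. and $\mathcal H$ is a finite family of $[0,1]$-valued functions, then
$$\mathbb E\max_{h\in\mathcal H}\Big|\frac1t\sum_{s=1}^t h(Z_s)-\mathbb Eh(Z_1)\Big|\le\sqrt{\frac{\ln(2|\mathcal H|)}{2t}}.$$

## 3. Sources and systems

Fix $n$, a nonempty set $Q$ with $|Q|\le m$, and weights $w_q\ge0$ with $\sum_{q\in Q}w_q\le1$.

**Definition.** A *source* consists of:

* a finite alphabet $\Omega$ containing a distinguished copy of $Q$;
* a distribution $\lambda$ on $\Omega$ that gives the same mass $p>0$ to every $q\in Q$;
* a distribution $\nu$ on $\Omega^n$.

Its *deficiency* is

$$\delta=\frac{\mathrm{KL}(\nu\|\lambda^n)}{pn}.$$

Throughout, $X\sim\nu$, and $I$ is an independent uniform element of $[n]$. By (F2) and convexity, the law of $X_I$ has divergence at most $\delta p$ from $\lambda$. So (F4) gives

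$$\Pr[X_I=q]>p/2\quad\text{for all }q\in Q,\quad\text{provided }\delta<1/8. \tag{1}$$

For nonempty $B\subseteq Q$, let $\pi_B$ be the map on strings that replaces each symbol of $B$ by a new symbol $*$ and keeps all other symbols. A function of $(i,x)\in[n]\times\Omega^n$ is *$B$-blind* if it depends only on $(i,\pi_Bx)$.

### 3.1 Blind views say little about a random coordinate

Fix a nonempty $B\subseteq Q$ and $\theta\in[0,1/2]$. Let $S\subseteq[n]$ be $\theta$-random and independent of $(I,X)$. Put

$$Y=(S,X_S,\pi_BX),\qquad V=(I,Y).$$

Let $\rho$ be the law of $V$ conditioned on $\{I\notin S,\ X_I\in B\}$. For $v=(i,y)$ in the support of $\rho$ and $q\in B$, put

$$\alpha_q(v)=\Pr[X_i=q\mid Y=y].$$

For a list $q_1,\dots,q_r$ of elements of $B$, with repetitions allowed, let $\rho_{q_1,\dots,q_r}$ be the distribution proportional to $\rho(v)\prod_{j}\alpha_{q_j}(v)$. In particular, $\rho_q$ is the law of $V$ conditioned on $\{I\notin S,\ X_I=q\}$. Finally, define

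$$\beta(\delta)=(m+1)m^{m+1}\sqrt{8\delta}.$$

**Lemma 4.** If $\beta(\delta)<1$ and $r\le m+1$, then $\rho_{q_1,\dots,q_r}$ is well defined and

$$\mathrm{TV}(\rho_{q_1,\dots,q_r},\rho)\le\beta(\delta).$$

*Proof.* Let $b=|B|$ and let $\mathsf u$ be the uniform distribution on $B$. For fixed $S$, the view $Y$ is computed from $X$ coordinate by coordinate. Hence $\lambda^n$ conditioned on a value of $Y$ is a product distribution. Its $i$-th factor is $\mathsf u$ whenever $i\notin S$ and $(\pi_BX)_i=*$. By (F1) and (F2),

$$\Pr[I\notin S,\ X_I\in B]\cdot\mathbb E_{v\sim\rho}\,\mathrm{KL}(\alpha(v)\|\mathsf u)\le\frac1n\mathrm{KL}(\nu\|\lambda^n)=\delta p.$$

Since $\beta(\delta)<1$ implies $\delta<1/8$, (1) shows that the probability on the left is at least $p/4$. By (F3) and Jensen's inequality, $\mathbb E_\rho\|\alpha-\mathsf u\|_1\le\sqrt{8\delta}$.

Let $\omega=\prod_{j=1}^r(b\,\alpha_{q_j})$. Each factor lies in $[0,b]$, so telescoping gives $|\omega-1|\le rb^r\|\alpha-\mathsf u\|_1$. Thus $\mathbb E_\rho|\omega-1|\le\beta(\delta)<1$, and in particular $\mathbb E_\rho\omega>0$. Finally,

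$$\|\rho_{q_1,\dots,q_r}-\rho\|_1=\mathbb E_\rho\Big|\frac{\omega}{\mathbb E_\rho\omega}-1\Big|\le|1-\mathbb E_\rho\omega|+\mathbb E_\rho|\omega-1|\le2\beta(\delta).\qquad∎$$

### 3.2 Systems

**Definition.** A *system* consists of:

* a source in which $\Pr[X_I=q]>0$ for all $q\in Q$;
* a nonempty family $\mathcal F$ of nonempty subsets of $Q$, called *scopes*, that is closed under taking supersets within $Q$;
* for each $C\in\mathcal F$, a finite alphabet $\Sigma_C$ and a $C$-blind function $f_C:[n]\times\Omega^n\to\Sigma_C$;
* for each $q\in Q$, a payoff $u_q:\prod_{C\in\mathcal F}\Sigma_C\to[0,1]$ that depends only on the components $\sigma_C$ with $q\in C$.

We think of $\sigma_C$ as a variable with scope $C$. Writing $f=(f_C)_{C\in\mathcal F}$, define the *optimum*, *performance* and *size* of the system by

$$\mathrm{opt}=\max_\sigma\sum_{q\in Q}w_qu_q(\sigma),\qquad
\mathrm{perf}=\sum_{q\in Q}w_q\,\mathbb E\big[u_q(f(I,X))\mid X_I=q\big],\qquad
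\Lambda=\sum_{C\in\mathcal F}\ln|\Sigma_C|.$$

Our goal is to show that performance cannot much exceed the optimum when the deficiency is small. This is immediate if only one scope is left.

**Lemma 5.** If $\mathcal F=\{Q\}$ and $\beta(\delta)<1$, then $\mathrm{perf}\le\mathrm{opt}+\beta(\delta)$.

*Proof.* Apply Lemma 4 with $B=Q$ and $\theta=0$. The value $f_Q(I,X)$ is a function $h(V)$ of $V$. Therefore

$$\mathrm{perf}=\sum_qw_q\,\mathbb E_{v\sim\rho_q}u_q(h(v))\le\mathbb E_{v\sim\rho}\sum_qw_qu_q(h(v))+\beta(\delta)\le\mathrm{opt}+\beta(\delta).\qquad∎$$

## 4. Eliminating a variable

**Lemma 6 (elimination).** Let $0<\eta<1$. Consider a system of size $\Lambda$ and deficiency $\delta$, with $\beta(\delta)\le\eta$. Let $B\ne Q$ be an inclusion-minimal member of $\mathcal F$. Let $t,T$ be positive integers with

$$t\ge\frac{\ln(2|\Sigma_B|)}{\eta^2},\qquad T\ge\frac{m\Lambda}{\eta^2}.$$

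Then there is a system with scopes $\mathcal F'=\mathcal F\setminus\{B\}$ such that:

1. $\delta'\le2(1+mt)(2mT)^m\,\delta$;
2. $\Lambda'\le(1+mt)\Lambda$, and only the alphabets of strict supersets of $B$ change;
3. $\mathrm{opt}'\le\mathrm{opt}$;
4. $\mathrm{perf}'\ge\mathrm{perf}-12\eta$.

*Proof.* Since $B$ is minimal and $B\ne Q$, the family $\mathcal F'$ is nonempty and closed under taking supersets. Put $b=|B|$ and $\gamma=1/(2T)$. For $q\in B$, collect the other variables of constraint $q$ into

$$z_q(i,x)=\big(f_C(i,x)\big)_{C\in\mathcal F',\ q\in C}.$$

This function takes at most $e^\Lambda$ values. For $q\in B$ we write the payoff as $u_q(h,z)$, where $h\in\Sigma_B$ and $z$ lists the other variables of constraint $q$.

### Step 1. Choosing $\theta$

Let $S,Y,V$ be as in Section 3.1. Let $L\subseteq[n]$ be $\gamma$-random and independent of $(I,X,S)$. We claim that there is $\theta\in[0,1/2]$ such that, for every $q\in B$,

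$$\mathrm{MI}\big(z_q(I,X)\,;\,(L,X_L)\mid V\big)\le\eta^2
\quad\text{under the law conditioned on }\{X_I=q,\ I\notin S,\ I\in L\}. \tag{2}$$

To prove this, fix $q\in B$ and condition on $X_I=q$. Given $I$, let $R_1,\dots,R_T$ be $\gamma$-random subsets of $[n]\setminus\{I\}$, independent of each other and of $X$. For $0\le r\le T$, put $S_r=R_1\cup\dots\cup R_r$ and

$$H^q_r=H\big(z_q(I,X)\mid I,\pi_BX,S_r,X_{S_r}\big)\in[0,\Lambda].$$

The set $S_r$ is $\theta_r$-random in $[n]\setminus\{I\}$, where $\theta_r=1-(1-\gamma)^r\le1/2$.

Take $\theta=\theta_r$ with $r<T$. Under the conditioning in (2), the pair $(S,L)$ is distributed as $(S_r,R_{r+1}\cup\{I\})$. The symbol $X_I$ is constant. Given $(I,S_{r+1})$, the pair $(S_r,R_{r+1})$ is independent of $X$. Hence the mutual information in (2) equals $H^q_r-H^q_{r+1}$.

These differences are therefore nonnegative, and their sum over $q\in B$ and $0\le r<T$ is at most $m\Lambda$. For some $r$, their sum over $q\in B$ is at most $m\Lambda/T\le\eta^2$. Fix $\theta=\theta_r$ for this $r$.

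### Step 2. The new source

Consider the following experiment.

* Draw $X\sim\nu$. Independently draw the following subsets of $[n]$: a $\theta$-random set $S$, a $\gamma$-random set $L_q$ for each $q\in B$, and a $b^{-b}$-random set $U$.
* For each $q\in B$, independently draw $X^{q,1}$ from $\nu$, conditioned on agreeing with $X$ on $S$ and having the same image under $\pi_B$.
* For each $q\in B$ and $2\le s\le t$, independently draw $X^{q,s}$ from $\nu$, conditioned on agreeing with $X^{q,1}$ on $S\cup L_q$ and having the same image under $\pi_B$.

Let $X'$ be the string over $\Omega'=\Omega^{1+bt}\times\{0,1\}^{b+2}$ with symbols

$$X'_i=\Big(X_i,\ (X^{q,s}_i)_{q\in B,\,s\in[t]},\ \mathbf 1[i\in S],\ (\mathbf 1[i\in L_q])_{q\in B},\ \mathbf 1[i\in U\text{ or }X_i\in B]\Big).$$

Let $\nu'$ be its law. Every conditioning in the experiment is coordinatewise. So the same experiment, run with $\lambda^n$ in place of $\nu$, produces a product distribution $(\lambda')^n$. This defines $\lambda'$.

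*Divergence.* The random sets have the same law in both experiments, so fix them. Each resampling step draws from $\nu$ conditioned on the value that a fixed function takes on an earlier string. Inductively, every string has marginal law $\nu$. By (F1), each of the $bt$ steps contributes at most $\mathrm{KL}(\nu\|\lambda^n)$ to the chain rule. Since $X'$ is a function of the sets and strings,

$$\mathrm{KL}(\nu'\|(\lambda')^n)\le(1+bt)\,\mathrm{KL}(\nu\|\lambda^n). \tag{3}$$

*The new copy of $Q$.* For $a\in Q$, let $a'\in\Omega'$ be the following symbol:

* its first entry is $a$;
* its $(q,s)$ entry is $q$ if $a\in B$, and is $a$ if $a\notin B$;
* its bit for $S$ is $0$, and all its other bits are $1$.

The distinguished copy of $Q$ in $\Omega'$ is $\{a':a\in Q\}$. All these symbols have the same $\lambda'$-mass,

$$p'=p(1-\theta)\gamma^b\,b^{-b}.$$

For $a\in B$, the factor $b^{-b}$ is the probability that $X^{q,1}_i=q$ for every $q\in B$. The remaining copies then agree because $i\in L_q$. For $a\notin B$, all copies equal $a$ automatically, and the factor comes from $U$.

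Thus $p/p'\le2(2mT)^m$. Together with (3), this proves assertion 1.

### Step 3. The new variables and payoffs

Call $(q,s,C)$ a *record* if $q\in B$, $s\in[t]$, $C\in\mathcal F'$ and $q\in C$. Its *home* is $B\cup C$. Since $B$ is minimal and $C\ne B$, the home strictly contains $B$. It therefore belongs to $\mathcal F'$.

For $D\in\mathcal F'$, let $\mathcal R_D$ be the set of records with home $D$. Write a string $x'\in(\Omega')^n$ in terms of its component strings $x$ and $x^{q,s}$, and define

$$\Sigma'_D=\Sigma_D\times\prod_{(q,s,C)\in\mathcal R_D}\Sigma_C,\qquad
f'_D(i,x')=\Big(f_D(i,x),\ \big(f_C(i,x^{q,s})\big)_{(q,s,C)\in\mathcal R_D}\Big).$$

Each $C$ occurs in at most $bt$ records, and every home strictly contains $B$. This proves assertion 2.

*The function $f'_D$ is $D$-blind.* Change one symbol of $x'$ from $a_1'$ to $a_2'$, where $a_1,a_2\in D$. The string $x$ changes within $D$, so $f_D(i,x)$ is unchanged.

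Now let $(q,s,C)\in\mathcal R_D$, so that $D=B\cup C$. For every $a\in D$, the $(q,s)$ entry of $a'$ lies in $C$: it is $q\in C$ if $a\in B$, and it is $a\in C$ otherwise. Hence $x^{q,s}$ changes only within $C$, and $f_C(i,x^{q,s})$ is unchanged.

*Payoffs.* We decode any assignment $\sigma'$ of the new variables into an assignment $\sigma$ of the old ones. For $D\in\mathcal F'$, let $\sigma_D$ be the first component of $\sigma'_D$. For $q\in B$ and $s\in[t]$, let $z^{q,s}$ list the values that $\sigma'$ gives to the records $(q,s,C)$. Let $\sigma_B$ be

$$\hat h=\operatorname*{arg\,max}_{h\in\Sigma_B}\ \sum_{q\in B}w_q\cdot\frac1t\sum_{s=1}^tu_q(h,z^{q,s}), \tag{4}$$

with ties broken in a fixed order. Set $u'_a(\sigma')=u_a(\sigma)$ for every $a\in Q$.

The payoff $u'_a$ depends only on variables whose scopes contain $a$. If $a\notin B$, then $u_a$ does not use $\sigma_B$. If $a\in B$, then $\sigma_B$ is computed from variables whose scopes contain $B$, and hence contain $a$.

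Each $\sigma'$ has the same weighted payoff as its decoding. This proves assertion 3.

### Step 4. Conditioning on the special coordinate

Let $I$ be uniform and independent of the experiment, and let $E_a$ be the event $X'_I=a'$. Write

$$\mathrm{old}_a=\mathbb E[u_a(f(I,X))\mid X_I=a],\qquad \mathrm{new}_a=\mathbb E[u'_a(f'(I,X'))\mid E_a].$$

Suppose first that $a\notin B$. Then $E_a$ says that $X_I=a$, that $I\notin S$, and that $I$ lies in $U$ and in every $L_q$. These membership conditions are independent of $(I,X)$. Hence $\Pr[E_a]>0$ and $\mathrm{new}_a=\mathrm{old}_a$.

Now let $a\in B$. Then

$$E_a=\{I\notin S,\ X_I=a\}\cap\bigcap_{q\in B}\{I\in L_q,\ X_I^{q,1}=q\}.$$

Call $\Gamma_q=(L_q,X^{q,1},\dots,X^{q,t})$ the $q$-th *group*. Given $V=v=(i,y)$ in the support of $\rho$, the string $X$ and the $b$ groups are mutually independent. The event $E_a$ imposes one condition on each of them, and it has conditional probability $\alpha_a(v)\prod_{q\in B}\gamma\,\alpha_q(v)$.

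Let $\rho^*$ be the distribution from Section 3.1 for the list of all elements of $B$. Let $\rho^*_a$ be the distribution for that list with $a$ appended. By Lemma 4 both are well defined, so $\Pr[E_a]>0$. Conditioned on $E_a$, we obtain the following description.

* The view $V$ has law $\rho_a^*$.
* Given $V=(i,y)$, the string $X$ and the groups remain independent.
* The string $X$ has its law conditioned on $Y=y$ and $X_i=a$.
* The group $\Gamma_q$ has its law conditioned on $Y=y$, $i\in L_q$ and $X_i^{q,1}=q$.

The last law does not depend on $a$. Write $\mathbb E^{v}$ for expectation over the groups under these laws. It is defined whenever all $\alpha_q(v)$ are positive, and hence on the supports of $\rho^*$ and $\rho_a^*$.

For $h\in\Sigma_B$ and $v=(i,y)$ with $\alpha_a(v)>0$, put

$$g_a(v,h)=\mathbb E\big[u_a(h,z_a(i,X))\mid Y=y,\ X_i=a\big].$$

For the assignment $f'(i,X')$, the lists in (4) are $z^{q,s}=z_q(i,X^{q,s})$. So, given $v$, the value $\hat h$ depends only on the groups. Also, $f_B$ is $B$-blind, so $f_B(I,X)$ is a function $h_0(V)$. Therefore

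$$\mathrm{new}_a=\mathbb E_{v\sim\rho_a^*}\mathbb E^v g_a(v,\hat h),\qquad
\mathrm{old}_a=\mathbb E_{v\sim\rho_a}\,g_a(v,h_0(v)).$$

The second identity uses that the event $I\notin S$ is independent of $(I,X)$.

By Lemma 4, both $\rho_a^*$ and $\rho_a$ are within total variation distance $2\eta$ of $\rho^*$. Since the weights sum to at most $1$,

$$\mathrm{perf}-\mathrm{perf}'\le4\eta+\mathbb E_{v\sim\rho^*}\mathbb E^v\sum_{q\in B}w_q\big(g_q(v,h_0(v))-g_q(v,\hat h)\big). \tag{5}$$

### Step 5. The sampled best response is nearly optimal

For $q\in B$, define the sampling error

$$e_q=\max_{h\in\Sigma_B}\Big|\frac1t\sum_{s=1}^tu_q(h,z^{q,s})-g_q(v,h)\Big|.$$

Since $\hat h$ maximizes the sum in (4),

$$\sum_{q\in B}w_q\big(g_q(v,h_0(v))-g_q(v,\hat h)\big)\le2\sum_{q\in B}w_qe_q. \tag{6}$$

Fix $q\in B$ and $v=(i,y)$ with $\alpha_q(v)>0$. Work under the conditioned law of $\Gamma_q$ from Step 4, and let $W=(L_q,X^{q,1}_{L_q})$. Let $P$ be the law of $z^{q,1}$, and let $P_W$ be its law given $W$. Then $g_q(v,h)=\mathbb E_{z\sim P}\,u_q(h,z)$.

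The conditions $i\in L_q$ and $X_i^{q,1}=q$ are determined by $W$. So, given $W$, the string $X^{q,1}$ has law $\nu$ conditioned on the view $y$ and on its values on $L_q$. This is the law from which $X^{q,2},\dots,X^{q,t}$ are drawn. Hence, given $W$, the lists $z^{q,1},\dots,z^{q,t}$ are i.i.d. with law $P_W$. By (F5) and the choice of $t$,

$$\mathbb E\,e_q\le\eta+\tau_q(v),\qquad\text{where }\ \tau_q(v)=\mathbb E_W\mathrm{TV}(P_W,P)\in[0,1].$$

By (F3) and Jensen's inequality, $\tau_q(v)^2\le\mathrm{MI}(z^{q,1};W)$.

Now draw $v$ from $\rho_q$. The triple $(v,L_q,X^{q,1})$ then has exactly the law of $(V,L,X)$ under the conditioning in (2). Thus $\mathbb E_{\rho_q}\tau_q^2\le\eta^2$, and so $\mathbb E_{\rho_q}\tau_q\le\eta$. Since $\mathrm{TV}(\rho_q,\rho^*)\le2\eta$, we get $\mathbb E_{\rho^*}\tau_q\le3\eta$. Therefore

$$\mathbb E_{v\sim\rho^*}\mathbb E^v e_q\le4\eta.$$

Combining this with (5) and (6) gives $\mathrm{perf}-\mathrm{perf}'\le4\eta+8\eta$. This proves assertion 4. ∎

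## 5. Proof of Theorem 2

### 5.1 Eliminating all variables

Put $K=(5m+6)\,2^{m^2+2m-2}$.

**Proposition 7.** Let $0<\varepsilon\le1$, and let $M\ge24\cdot2^m/\varepsilon$ be an integer. Every system of size at most $M$ and deficiency at most $M^{-K}$ satisfies $\mathrm{perf}\le\mathrm{opt}+\varepsilon/2$.

*Proof.* Put $\eta=\varepsilon/(24\cdot2^m)$. Then $M$ is at least each of $1/\eta$, $2m$ and $8$. Define

$$M_1=M,\qquad M_{j+1}=M_j^{\,2^{m+2}},\qquad N=M_m.$$

Then $N=M^{2^{m^2+m-2}}$, so $M^{-K}=N^{-(5m+6)2^m}$.

We proceed in phases $j=1,\dots,|Q|-1$. In phase $j$ we eliminate the scopes of cardinality $j$ one at a time, using Lemma 6 with $t=M_j^4$ and $T=N^4$. Each scope is minimal when it is eliminated. There are at most $2^m-2$ eliminations in all. We check the hypotheses of Lemma 6 inductively.

*Size.* Suppose the size is at most $M_j$ at the start of phase $j$. The alphabets of scopes of cardinality $j$ do not change during this phase. So for each such scope $B$,

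$$\ln(2|\Sigma_B|)/\eta^2\le(M_j+1)M_j^2\le t.$$

The phase has at most $2^{m-1}$ steps, and each multiplies the size by at most $1+mt\le M_j^5$. The size therefore stays at most $M_j^{1+5\cdot2^{m-1}}\le M_{j+1}\le N$. In particular, $m\Lambda/\eta^2\le N^4=T$ at every step.

*Deficiency.* Each step multiplies the deficiency by at most

$$2(1+mt)(2mT)^m\le N\cdot N^5\cdot N^{5m}=N^{5m+6}.$$

After at most $2^m-2$ steps, we still have $\delta\le N^{-2(5m+6)}\le N^{-(2m+7)}$. Hence, throughout the process,

$$\beta(\delta)\le N^{m+2}\sqrt{N\cdot N^{-(2m+7)}}=1/N\le\eta.$$

At the end only the scope $Q$ remains. The optimum has not increased, and the performance has dropped by at most $12\eta(2^m-2)$. By Lemma 5, the original system satisfies

$$\mathrm{perf}\le\mathrm{opt}+\eta+12\eta(2^m-2)\le\mathrm{opt}+\varepsilon/2.\qquad∎$$

### 5.2 From a game to a system

Define

$$C(m)=(2m+7)(K+1),\qquad M=\lceil24\cdot2^m\,m\ell/\varepsilon\rceil,\qquad p=\frac{\varepsilon}{8m}.$$

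Since $\ell/\varepsilon\ge2$, we have $M\le(\ell/\varepsilon)^{2m+7}$, and so $c\le M^{-K-1}$. In particular,

$$c/p\le M^{-K}\qquad\text{and}\qquad\sqrt{c/2}\le\varepsilon/8. \tag{7}$$

Fix a strategy for $G^n$ and a distribution $\nu$ with $\mathrm{KL}(\nu\|\mu^n)\le cn$. Let $Q_0=\mathrm{supp}\,\mu$ and $Q=\{q\in Q_0:\mu(q)\ge p\}$. The set $Q$ is nonempty, and $\mu(Q_0\setminus Q)\le\varepsilon/8$. Set $w_q=\mu(q)$ for $q\in Q$.

*The source.* Let $\Omega=Q_0\times\{0,1\}$, where the second entry is a mark. Given a string over $Q_0$, mark its coordinates independently. A symbol $q\in Q$ is marked with probability $p/\mu(q)$, and other symbols are never marked. Identify $q\in Q$ with the marked symbol $(q,1)$.

Applying this procedure to $\mu$ and to $\nu$ defines a source in which every distinguished symbol has reference mass $p$. Marking does not increase divergence. By (7), the deficiency is at most $c/p\le M^{-K}$. By (1), every distinguished symbol occurs with positive probability.

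*The variables.* Let $\mathcal F$ consist of all nonempty subsets of $Q$. For a player $j$ and a question $y$ to that player, put $Q_{j,y}=\{q\in Q:q^j=y\}$. For $D\in\mathcal F$, let

$$\Sigma_D=\prod_{(j,y):\,Q_{j,y}=D}A_j,$$

where an empty product is a one-point set. Each player contributes at most $m$ factors in total, so the size is at most $m\ell\le M$.

The $(j,y)$ component of $f_D(i,x)$ is the $i$-th answer of player $j$ on the question string $x$, with marks ignored. All tuples in $Q_{j,y}$ give player $j$ the same question. Hence $f_D$ is $D$-blind.

*The payoffs.* Let $u_q$ be the payoff of $G$ on the tuple $q$ and the answers stored in the components $(1,q^1),\dots,(k,q^k)$. Every assignment extends to a strategy for $G$, and payoffs are nonnegative. Thus $\mathrm{opt}\le\mathrm{val}(G)$.

*Conclusion.* Draw the questions from $\nu$ and draw $I$ uniformly. Let $\bar\nu$ be the law of the $I$-th tuple. Let $r_q$ be the expected payoff in coordinate $I$ given that this tuple is $q$, with $r_q=0$ if $\bar\nu(q)=0$.

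Given that the $I$-th tuple is $q$, its mark is independent of $I$ and of the question string. So $\mathrm{perf}=\sum_{q\in Q}\mu(q)r_q$. By (F2), convexity, (F3) and (7), we have $\mathrm{TV}(\bar\nu,\mu)\le\varepsilon/8$. By Proposition 7, the expected average payoff is

$$\sum_{q\in Q_0}\bar\nu(q)r_q\le\mathrm{perf}+\frac\varepsilon8+\frac\varepsilon8\le\mathrm{val}(G)+\frac{3\varepsilon}4 .$$

This proves Theorem 2, and with it Theorem 1. ∎

## 6. Proof of Theorem 3

We begin with a two-player game with long answers, following Feige and Verbitsky [FV]. We then use two more players to shorten the answers.

The second step uses PCPs of proximity [BGHSV, DR] in the following form. There are absolute constants $r\in\mathbb N$ and $\kappa>0$ with this property. For every $d$ and every $P\subseteq\{0,1\}^d$, there is a finite list of constraints on $d$ Boolean input variables and some Boolean auxiliary variables. Each constraint reads $r$ variables, and:

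* every input in $P$ has an extension satisfying all the constraints;
* if an input has relative distance at least $1/16$ from every element of $P$, then every extension violates at least a $\kappa$ fraction of the constraints.

**The two-player game.** Fix $n$, a large integer $N$, and a set $R\subseteq[N]^n\times[N]^n$. The players receive independent uniform questions $x,y\in[N]$. They answer $(i,\mathbf x)$ and $(j,\mathbf y)$ in $[n]\times[N]^n$. They win if

$$i=j,\qquad\mathbf x_i=x,\qquad\mathbf y_i=y,\qquad(\mathbf x,\mathbf y)\in R.$$

Choose $R$ uniformly at random and fix a strategy. Let $d(\mathbf x,\mathbf y)$ count the question pairs on which the strategy outputs these two strings and passes the first three checks. Any such pair equals $(\mathbf x_i,\mathbf y_i)$ for some $i$. Hence $d\le n$, $\sum d\le N^2$ and $\sum d^2\le nN^2$.

The number of winning question pairs is $\sum_{(\mathbf x,\mathbf y)\in R}d(\mathbf x,\mathbf y)$, which has mean at most $N^2/2$. By Hoeffding's inequality, it exceeds $3N^2/4$ with probability at most $e^{-N^2/(8n)}$. There are $(nN^n)^{2N}$ strategies. So for large $N$, the value is at most $3/4$ with probability greater than $1/2$.

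By symmetry, $R$ has density at least $1/2$ with probability at least $1/2$. Fix an $R$ with both properties.

**The four-player game.** Encode the answers above by a binary code $\mathrm{Enc}$ of relative distance at least $1/2$ and some length $L$, such as a Hadamard code. Let $P_{xy}\subseteq\{0,1\}^{2L}$ consist of the concatenations $\mathrm{Enc}(a)\mathrm{Enc}(b)$ for which $(a,b)$ wins on $(x,y)$. Fix a PCP of proximity for each $P_{xy}$, with input variables named $1,\dots,2L$.

The verifier draws $(x,y)$. She sends $x$ to player 1, $y$ to player 2, and $(x,y)$ to players 3 and 4. In the same round she performs one of two tests, each with probability $1/2$.

* *Consistency test.* Send a uniform $v\in[2L]$ to players 1, 2 and 3, who each return a bit. Accept if player 3 agrees with player 1 when $v\le L$, and with player 2 when $v>L$.
* *Proof test.* Send a uniform constraint for $P_{xy}$ to player 4, who returns $r$ bits. Send a uniformly chosen variable of that constraint to player 3, who returns a bit. Accept if player 4's bits satisfy the constraint and agree with player 3's bit.

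Player 3 receives only $(x,y)$ and the name of a variable, and is not told which test is used. Players who are not involved in a test receive a dummy symbol in place of the additional question. The total answer length is $r+3$ bits.

**One copy.** Fix a strategy. Players 1 and 2 define tables $F_x,F'_y\in\{0,1\}^L$. Decode them to nearest codewords, obtaining answers $a(x)$ and $b(y)$. These answers lose the two-player game on at least a quarter of the pairs $(x,y)$.

Fix such a pair. Every winning pair of answers differs from $(a(x),b(y))$ in some component. In that component, its encoding has relative distance at least $1/4$ from the corresponding table. So $F_xF'_y$ has relative distance at least $1/8$ from every element of $P_{xy}$.

Player 3 defines an assignment to all variables of the PCP of proximity. If its input part has distance at least $1/16$ from $F_xF'_y$, the consistency test rejects with probability at least $1/16$. Otherwise the input part has distance at least $1/16$ from every element of $P_{xy}$, and the proof test rejects with probability at least $\kappa/r$. Hence $\mathrm{val}(G)\le1-\varepsilon_0$, where

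$$\varepsilon_0=\tfrac18\min\{1/16,\ \kappa/r\}.$$

**$n$ copies.** Player 1 knows $\mathbf x=(x_1,\dots,x_n)$, player 2 knows $\mathbf y=(y_1,\dots,y_n)$, and players 3 and 4 know both. In coordinate $i$, players 1 and 2 answer according to $\mathrm{Enc}(i,\mathbf x)$ and $\mathrm{Enc}(i,\mathbf y)$.

If $(\mathbf x,\mathbf y)\in R$, the concatenation of these codewords lies in $P_{x_iy_i}$. Players 3 and 4 then answer according to a fixed satisfying extension of it. So the players win every coordinate whenever $(\mathbf x,\mathbf y)\in R$, and this has probability at least $1/2$. ∎

## 7. Remaining questions

Our exponent $C(m)$ is large, and for two players the bounds of Raz and Holenstein are quantitatively much stronger. Theorem 3 shows that some dependence on $m$ is necessary. It leaves room for a rate polynomial in $\varepsilon/(m\ell)$ when the number of players is fixed. It also leaves open whether a rate independent of $m$ holds for exactly three players. Finally, our proof evaluates one strategy on several question strings at once, so it does not apply to entangled players.
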